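\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\poly}{\mathrm{poly}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ph}{ph}
\DeclareMathOperator{\TaQ}{TaQ}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator*{\avg}{avg}

\title{Real Root Counting Is in Arithmetic $\mathrm{AC}^0$ with Sign Gates\\
\large A Sturm Theorem Without Remainder Sequences\\
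and a Transfer Theorem over the Reals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The number of real roots of a polynomial can be computed from its
coefficients by arithmetic circuits with sign gates that have polynomial size
and constant depth. The circuits are exact on all inputs, over every real
closed field, and need no bound on the size or separation of the roots.
Sturm's method cannot give this result, since Ferman proved that Euclidean
remainder sequences have no such circuits.

Our method starts from an inequality that does not depend on scale: at a
nonreal root of a real polynomial of degree $n$, some derivative makes an
angle of at least $1/(8n)$ with the real axis. Averaging the phases of
suitable products of derivatives therefore cancels the nonreal roots and keeps
the real ones. The phase sums involved can be read from the signs of
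polynomially many symmetric functions.

It follows that any fixed number of real quantifiers can be eliminated in
polynomial size and constant depth. The existential theory of the reals, with
real inputs and any number of variables, has circuits of singly exponential
size and absolutely bounded depth. From this we derive a transfer theorem: if
$\mathsf P_\R\ne\mathsf{NP}_\R$ in the Blum--Shub--Smale model, then the
permanent has no constant-free arithmetic circuits of polynomial size.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

For $f,q\in\R[x]$ with $f$ monic, the \emph{Tarski query} is
\[
\TaQ(f,q)=\sum_{\alpha\in\R,\ f(\alpha)=0}\sgn q(\alpha).
\]
For $q=1$ it is the number of distinct real roots of $f$. The theorems of
Sturm and Sylvester compute it from the signed remainder sequence
\[
R_0=f,\qquad R_1=f'q,\qquad R_{i+1}=-(R_{i-1}\bmod R_i),
\]
and it is the basic subroutine of exact real algebraic geometry \cite{BPR}.
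Its standard parallel algorithms use subresultants or other determinants and
have depth $O(\log^2n)$ \cite{BKR}.

Andrews and Wigderson \cite{AW} showed that the greatest common divisor can be
computed in polynomial size and constant depth, without running Euclid's
algorithm. Ferman \cite{Fer} proved that the remainder sequence itself cannot
be so computed, and that the same holds for principal subresultants and Hankel
determinants. He reports that Andrews and Wigderson found his main theorem
independently. These lower bounds apply to the data used by the classical
root-counting methods of Sturm, Hermite and Habicht. Ferman asks which other
classical algorithms have a final invariant that is easier than their
intermediate data. We show that Sturm's algorithm is one.

Zero tests alone cannot distinguish $x^2-a$ from $x^2+a$ for generic $a$, so
our circuits branch on signs. They have addition and multiplication gates of
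unbounded fan-in, rational constants, and unary gates $\sgn$. We call them
\emph{sign circuits}.

\begin{theorem}[Main theorem]\label{thm:main}
For monic $f$ of degree $n$ and $q$ of degree at most $d$, the number
$\TaQ(f,q)$ is computed from the coefficients by a sign circuit of size
$(n+d)^{O(1)}$ and depth $O(1)$. The same circuit is correct over every real
closed field.
\end{theorem}

The theorem extends from one variable to several in two ways.

\begin{theorem}[Quantifier elimination]\label{thm:qe}
Fix $\ell$. Let $P_1,\ldots,P_s$ be polynomials of degree at most $d$ in
$x_1,\ldots,x_\ell$, and let $B$ be a constant-depth threshold circuit of size
$s^{O(1)}$. For any quantifiers $\mathsf Q_i\in\{\exists,\forall\}$, the truth
value of
\[
\mathsf Q_1x_1\cdots\mathsf Q_\ell x_\ell\quad
B(\sgn P_1(x),\ldots,\sgn P_s(x))
\]
is computed from the coefficients of the $P_i$ by a sign circuit of size
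$(s+d)^{O_\ell(1)}$ and depth $O_\ell(1)$.
\end{theorem}

\begin{theorem}[Existential theory]\label{thm:exists}
Let $\sigma\in\{-1,0,1\}^s$ and $d\ge1$. There is a sign circuit that takes the
coefficients of $P_1,\ldots,P_s\in\R[x_1,\ldots,x_\ell]$, of degree at most
$d$, and decides whether some $x\in\R^\ell$ satisfies $\sgn P_i(x)=\sigma_i$
for all $i$. Its size is $(2d)^{O((\ell+s)^2)}$, and its depth is bounded
independently of $\ell$, $s$ and $d$.
\end{theorem}

The last result connects the two main algebraic versions of the
$\mathsf P$ versus $\mathsf{NP}$ problem. A \emph{constant-free} circuit uses
$+,-,\times$ and the constant $1$.

\begin{theorem}[Transfer theorem]\label{thm:transfer}
If the permanent has constant-free arithmetic circuits of polynomial size,
then $\mathsf P_\R=\mathsf{NP}_\R$ in the model of Blum, Shub and Smale
\cite{BSS}. In particular, $\mathsf P_\R\ne\mathsf{NP}_\R$ implies
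$\mathsf{VP}^0\ne\mathsf{VNP}^0$.
\end{theorem}

Koiran and Perifel \cite{KP09} proved a transfer theorem over the reals under
the stronger hypothesis that the polynomial-space class $\mathsf{VPSPACE}$ is
easy. Theorem~\ref{thm:transfer} needs only the permanent.

Over the complex numbers, Andrews, Garg and Schost \cite{AGS} computed
multivariate resultants in constant depth and placed Hilbert's Nullstellensatz
in the counting hierarchy $\CH$. We also recall two preprints from 2026: one by
B\"urgisser proving the complex analogue of Theorem~\ref{thm:transfer}, and one
by Meiburg placing the existential theory of the reals with \emph{integer}
inputs in $\CH$. We mention these two from memory and do not use them, and we
claim no novelty for the Boolean consequences of our theorems. For integer
inputs one can approximate roots to a precision fixed by the bit length, as in
the parallel algorithms of Neff \cite{Nef} and Je\v r\'abek \cite{Jer}. For real
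inputs no precision fixed in advance suffices.

\subsection*{Outline of the proof}

For a complex number $z\ne0$, write $\ph(z)=z/|z|$.

\paragraph{Step 1: derivatives detect nonreal roots.}
A nonreal root $\alpha$ may be arbitrarily close to the real axis. Even so,
one of the numbers $u_k=\ph(f^{(k)}(\alpha))^2$ is at distance at least
$1/(4n)$ from $1$. At a real root, every $u_k$ that is defined equals $1$.

\paragraph{Step 2: averaging removes the nonreal roots.}
Put $v_e=q\prod_k(f^{(k)})^{2e_k}$, and ignore vanishing factors for now. At a
real root, $\ph(v_e(\alpha))=\sgn q(\alpha)$ for every $e$. At a nonreal root,
this phase has average close to zero over a fixed small set of exponent
vectors. So $\TaQ(f,q)$, counted with multiplicity, is the integer nearest to
$\avg_e\sum_\alpha\ph(v_e(\alpha))$.

\paragraph{Step 3: phase sums can be estimated from signs.}
It remains to estimate $\sum\ph(y_i)$, over the roots $y_i$ of a real
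polynomial, with small constant error. Unlike the number of real roots, this
sum is stable under small relative changes of the $y_i$. We group the roots
into blocks of nearly equal modulus and compare the sum of each block with its
radius.

\paragraph{What is new and what is borrowed.}
The new ingredient is the reduction in Steps 1 and 2. Step 3 adapts Graeffe's
method, in the Newton-polygon form of Ostrowski \cite{Ost} and the tangent form
of Malajovich and Zubelli \cite{MZ}. Symmetric functions of roots are computed
through power sums, as in \cite{AW}. Theorem~\ref{thm:exists} uses the standard
critical point method \cite{Ren,BPR}. The proof of
Theorem~\ref{thm:transfer} follows the plan of \cite{KP09}, including
Grigoriev's idea \cite{Gri} of locating a point by the signs of products. The
hash function used to choose these products is the powering construction of
\cite{AGHP}.

\section{Computational model and basic operations}

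The size of a circuit is its number of wires. Circuit families are nonuniform,
as in \cite{Fer}, and logarithms are to base two. All our circuits take signs
of polynomials once and then do only Boolean work.

\begin{definition}[Sign representation]
A \emph{sign representation} of a finitely valued function $\Phi$ on $\R^k$ has
two parts. The first is a division-free arithmetic circuit with rational
constants that computes \emph{test polynomials}
$T_1,\ldots,T_r\in\Z[y_1,\ldots,y_k]$. The second is a Boolean threshold
circuit that computes $\Phi(y)$ from $\sgn T_1(y),\ldots,\sgn T_r(y)$. Size and
depth refer to the two parts together.
\end{definition}

A threshold gate is simulated in constant depth by arithmetic and sign gates,
so a sign representation gives a sign circuit. We prove
Theorems~\ref{thm:main}--\ref{thm:exists} by constructing sign representations
over $\R$. The correctness of each one is a first-order sentence, so by
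Tarski's transfer principle it holds over every real closed field.

We freely substitute constant-depth integer polynomials for the variables of a
representation, run representations in parallel, and process their outputs by
constant-depth threshold circuits. An arithmetic circuit of size $s$ and
constant depth has degree $s^{O(1)}$. If a polynomial has degree at most $d$ in
each of $\ell$ chosen variables, then each coefficient with respect to those
variables is a fixed linear combination of $(d+1)^\ell$ evaluations. Hence
coefficient extraction adds only constant depth.

\subsection{Large parameters}

\begin{lemma}\label{lem:limit}
Let $\Psi(y,H)$ have a constant-depth sign representation of size $s$. For each
$y$, the value $\Psi(y,H)$ is constant for all sufficiently large $H$. This
eventual value, as a function of $y$, has a constant-depth sign representation
of size $s^{O(1)}$.
\end{lemma}

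\begin{proof}
Take as new test polynomials the coefficients of the $T_i(y,H)$ with respect to
$H$. For large $H$, the sign of $T_i(y,H)$ is that of its highest nonzero
coefficient, or zero if there is none. A constant-depth Boolean circuit finds
this sign and passes it to the old threshold circuit.
\end{proof}

\subsection{Symmetric functions of solutions}

The main theorem uses only the case $\ell=1$ of the next lemma, which is in
\cite{AW}.

\begin{lemma}\label{lem:symmetric}
For $1\le i\le\ell$ let $f_i=x_i^D-h_i(x_1,\ldots,x_\ell)$ with $\deg h_i<D$.
Let $\xi$ range over the $\Delta=D^\ell$ complex solutions of
$f_1=\cdots=f_\ell=0$, with multiplicity. If $\deg g\le d$ and $d\ge1$, then the
coefficients of $\prod_\xi(1+zg(\xi))$ are integer polynomials in the
coefficients of $g$ and the $h_i$. They have division-free circuits of size
$(2\ell d\Delta)^{O(\ell)}$ and absolutely bounded depth.
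\end{lemma}

\begin{proof}
The quotient algebra has as a basis the monomials with all exponents below $D$.
In this basis, multiplication by $g$ has integer polynomial entries and
eigenvalues $g(\xi)$. This gives integrality.

Let $J$ be the Jacobian determinant of the $f_i$. By the classical residue
formula for such systems (see \cite{CDS}), $\sum_\xi G(\xi)$ is the coefficient
of $(x_1\cdots x_\ell)^{-1}$ in $GJ/(f_1\cdots f_\ell)$, where $1/f_i$ is
expanded as $\sum_{m\ge0}h_i^mx_i^{-D(m+1)}$. The term with indices
$m_1,\ldots,m_\ell$ has degree at most $\deg G-\ell-\sum m_i$, so only indices
$m_i\le\deg G$ contribute. With $B=d\Delta$ and $k\le\Delta$ we get
\begin{equation}\label{eq:trace}
p_k:=\sum_\xi g(\xi)^k
=\bigl[(x_1\cdots x_\ell)^{D(B+1)-1}\bigr]\;
g^kJ\prod_{i=1}^\ell\sum_{m=0}^Bh_i^mx_i^{D(B-m)}.
\end{equation}
Newton's identities give
\begin{equation}\label{eq:newton}
\prod_\xi(1+zg(\xi))\equiv
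\sum_{i=0}^\Delta\frac1{i!}
\Bigl(\sum_{k=1}^\Delta\frac{(-1)^{k-1}p_kz^k}{k}\Bigr)^i
\pmod{z^{\Delta+1}}.
\end{equation}
Expand $J$ as a sum over permutations. Both formulas then consist of a bounded
number of nested sums, products and coefficient extractions, within the stated
size.
\end{proof}

\section{Detecting nonreal roots by phases}

\subsection{An angle bound for derivatives}

\begin{lemma}[Angle bound]\label{lem:angle}
Let $f\in\R[x]$ have degree $n$, and let $\alpha$ be a nonreal root of $f$. For
some $1\le j<n$,
\[
f^{(j)}(\alpha)\ne0
\qquad\text{and}\qquad
|\im f^{(j)}(\alpha)|\ge\frac{|f^{(j)}(\alpha)|}{8n}.
\]
\end{lemma}

\begin{proof}
Put $b_k=f^{(k)}(\alpha)/k!$, $h=\overline\alpha-\alpha$ and $\rho=n|h|>0$.
Choose $k$ to maximize $|b_k|\rho^k$. Since $b_0=0$ and $b_n\ne0$, we have
$k\ge1$ and $b_k\ne0$. Because $f$ is real, the Taylor expansion of $f^{(k-1)}$
from $\alpha$ to $\overline\alpha$ reads
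\[
\overline{b_{k-1}}-b_{k-1}
=kb_kh+\sum_{i=2}^{n-k+1}\binom{k-1+i}{i}b_{k-1+i}h^i.
\]
In this sum $\binom{k-1+i}{i}\le kn^{i-1}/i!$, and
$|b_{k-1+i}|\le|b_k|\rho^{1-i}$ by the choice of $k$. So the $i$th term has
modulus at most $k|b_kh|/i!$. As $\sum_{i\ge2}1/i!<3/4$,
\[
2|\im b_{k-1}|\ge\tfrac14|b_kh|>0.
\]
In particular $b_{k-1}\ne0$, so $k\ge2$. The choice of $k$ also gives
$|b_{k-1}|\le\rho|b_k|=n|b_kh|$. Take $j=k-1$.
\end{proof}

Since $|\ph(z)^2-1|=2|\im z|/|z|$, the lemma says that
\begin{equation}\label{eq:far}
\bigl|\ph(f^{(j)}(\alpha))^2-1\bigr|\ge\frac1{4n}.
\end{equation}

\subsection{A small set of exponents}

The index $j$ depends on the root. The next lemma treats all indices at once.
Let $M$ be the least power of two with $M\ge400n^2$, and write
$u^e=\prod_ku_k^{e_k}$.

\begin{lemma}\label{lem:exponents}
There is a multiset $\mathcal E\subseteq\{0,\ldots,M-1\}^n$ of size $n^{O(1)}$
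such that
\[
\Bigl|\avg_{e\in\mathcal E}u^e\Bigr|\le\frac1{10n}
\]
whenever $|u_1|=\cdots=|u_n|=1$ and $\max_k|u_k-1|\ge1/(5n)$.

There is also a multiset with this property that is indexed by strings of
length $O(\log^2n)$, with $e_k$ computable from the index and $k$ in time
$(\log n)^{O(1)}$.
\end{lemma}

\begin{proof}
The average of $u^e$ over the whole cube $\{0,\ldots,M-1\}^n$ is a product of
one-variable averages. Each has modulus at most $1$, and one has modulus at most
$2/(M|1-u_k|)\le1/(40n)$.

Put $W=200n^2M$. Suppose that, for every vector $w$ of $W$th roots of unity,
the averages of $w^e$ over $\mathcal E$ and over the cube differ by at most
$1/(40n)$. Given $u$, choose $w$ with $|u_k-w_k|\le\pi/W$ for all $k$. Then
$|u^e-w^e|\le nM\pi/W\le1/(50n)$ throughout the cube, and
\[
\Bigl|\avg_{e\in\mathcal E}u^e\Bigr|
\le\frac1{40n}+\frac2{50n}+\frac1{40n}<\frac1{10n}.
\]
By Hoeffding's inequality and a union bound over the $W^n$ vectors $w$, the
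supposition holds for some sample of $O(n^3\log W)$ points of the cube.

For the second assertion, note that $w^e$ is computed by a branching program of
width $W$ that reads $e_1,\ldots,e_n$ once, in order. Nisan's generator
\cite{Nis} approximates the probability of each final state of every such
program to within $1/(40nW)$. Its seed has length $O(\log^2n)$, and each output
block is computable in time polynomial in the seed length. Its outputs therefore
satisfy the supposition.
\end{proof}

\section{Estimating a phase sum from signs}

\begin{proposition}\label{prop:phase}
There is a constant-depth sign representation of size $n^{O(1)}$ with the
following property. On the coefficients of a monic $\chi\in\R[t]$ with nonzero
roots $y_1,\ldots,y_n\in\C$, it outputs an integer multiple of $1/(100n)$ that is
within $1/20$ of $\sum_i\ph(y_i)$.
\end{proposition}

For the analysis, order the roots so that $|y_1|\ge\cdots\ge|y_n|$. Put
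$\delta=1/(100n)$ and $N=3000n^4$. For $I\subseteq\{1,\ldots,n\}$ let
$y_I=\prod_{i\in I}y_i$, and define
\[
E_k=\sum_{|I|=k}y_I^N,\qquad
D_k=\sum_{|I|=k}y_I^N\sum_{i\in I}y_i
\qquad(0\le k\le n).
\]
These are the coefficients of $z^k$ and $z^kw$ in
$\prod_i\bigl(1+z(y_i^N+wy_i^{N+1})\bigr)$. By Lemma~\ref{lem:symmetric} they are
integer polynomials in the coefficients of $\chi$, with constant-depth circuits
of polynomial size. We also use the quantities
\[
m_k=|y_1\cdots y_k|^N\quad(0\le k\le n),\qquad
s_k=N\log|y_k/y_{k+1}|\quad(0<k<n),
\]
which the circuit does not compute. Always $|E_k|\le2^nm_k$. Call $k$ a
\emph{gap} if $k\in\{0,n\}$ or $s_k\ge20n$.

\begin{lemma}[Estimates at a gap]\label{lem:gap}
If $k$ is a gap, then $m_k/2\le|E_k|\le2m_k$. Moreover,
\[
\Bigl|\frac{D_k}{E_k}-(y_1+\cdots+y_k)\Bigr|\le\delta|y_{k+1}|
\]
when $0<k<n$, and the left side is zero when $k\in\{0,n\}$.
\end{lemma}

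\begin{proof}
For $k\in\{0,n\}$ each sum has one term. Let $0<k<n$. Consider a $k$-element set
$I\ne\{1,\ldots,k\}$, and let $a\le k$ be the least index missing from $I$. Then
\[
|y_I|^N\le m_k|y_{k+1}/y_a|^N\le2^{-20n}m_k.
\]
There are fewer than $2^n$ such sets, which proves the bounds on $E_k$.

The same set contributes $y_I^N\bigl(\sum_{i\in I}y_i-\sum_{i\le k}y_i\bigr)$ to
$D_k-(y_1+\cdots+y_k)E_k$. The factor in parentheses has modulus at most
$n|y_a|$. So the contribution has modulus at most
\[
nm_k|y_{k+1}|\,|y_{k+1}/y_a|^{N-1}\le n2^{-10n}m_k|y_{k+1}|.
\]
Sum over $I$, divide by $|E_k|\ge m_k/2$, and use $2n2^{-9n}\le\delta$.
\end{proof}

The circuit uses a substitute for gaps that can be tested by signs. Call $0$ and
$n$ \emph{corners}. Call an index $0<k<n$ a corner if
\begin{equation}\label{eq:corner}
E_k^{2(l-j)}-2^{48n^2(k-j)(l-k)}E_j^{2(l-k)}E_l^{2(k-j)}>0
\qquad\text{for all }0\le j<k<l\le n.
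\end{equation}

\begin{lemma}[Corners and gaps]\label{lem:corner}
Every corner is a gap. Every index $k$ that is not a corner has $s_k\le28n^2$.
\end{lemma}

\begin{proof}
Put $a_k=\log|E_k|$, allowing the value $-\infty$. Condition \eqref{eq:corner}
says that $E_k\ne0$ and that, for all $j<k<l$,
\begin{equation}\label{eq:slopes}
\frac{a_k-a_j}{k-j}-\frac{a_l-a_k}{l-k}>24n^2.
\end{equation}
We have $a_i\le\log m_i+n$ for every $i$, and $a_i\ge\log m_i-1$ when $i$ is a
gap.

Suppose $s_k>28n^2$. Then $k$ is a gap. The first fraction in \eqref{eq:slopes}
is at least $N\log|y_k|-(n+1)$, and the second is at most
$N\log|y_{k+1}|+(n+1)$. Their difference is at least $s_k-2n-2>24n^2$, so $k$ is
a corner.

Suppose instead that $k$ is not a gap and $E_k\ne0$. Let $j<k<l$ be the nearest
gaps on each side. The first fraction is at most $N\log|y_{j+1}|+(n+1)$, and the
second is at least $N\log|y_l|-(n+1)$. Their difference is at most
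\[
s_{j+1}+\cdots+s_{l-1}+2n+2\le20n(n-1)+2n+2\le24n^2,
\]
so $k$ is not a corner.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:phase}]
Let $j<l$ be consecutive corners. Put
\[
p=N(l-j),\qquad r=|E_l/E_j|^{1/p},\qquad
P=D_lE_j-D_jE_l,\qquad Q=E_lE_j.
\]
By Lemma~\ref{lem:corner}, the numbers $\log|y_i|$ with $j<i\le l$ lie in an
interval of length $28n^3/N$. By Lemma~\ref{lem:gap}, $\log r$ is within $2/N$ of
their mean. Hence $\bigl|\log(|y_i|/r)\bigr|\le30n^3/N=\delta$, which gives
\[
|y_i/r-\ph(y_i)|\le\delta\qquad(j<i\le l).
\]
Lemma~\ref{lem:gap} also shows that $P/Q=D_l/E_l-D_j/E_j$ is within
$2\delta|y_{j+1}|\le3\delta r$ of $y_{j+1}+\cdots+y_l$. Therefore the real number
$\beta=P/(Qr)$ satisfies
\[
\Bigl|\beta-\sum_{j<i\le l}\ph(y_i)\Bigr|\le(l-j+3)\delta.
\]
In particular $|\beta|\le2n$.

The radical $r$ need not be computed. The sign of $\beta$ is that of $PQ$. For
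$1\le i\le200n^2$, the inequality $|\beta|\ge i\delta$ is equivalent to
\begin{equation}\label{eq:quantize}
(100nP)^{2p}E_j^2-(iQ)^{2p}E_l^2\ge0.
\end{equation}
So $\delta\sgn(PQ)$ times the number of $i$ satisfying \eqref{eq:quantize} is
within $\delta$ of $\beta$.

Take as test polynomials the left sides of \eqref{eq:corner} and
\eqref{eq:quantize} and the products $PQ$, for all choices of the indices. The
threshold circuit finds the pairs of consecutive corners and adds their
estimates. There are at most $n$ such pairs, so the total error is at most
$5n\delta=1/20$.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\alpha_1,\ldots,\alpha_n$ be the complex roots of $f$, with multiplicity. We
first compute
\[
\TaQ^*(f,q)=\sum_{i:\ \alpha_i\in\R}\sgn q(\alpha_i).
\]
Let $\mathcal E$ be the first multiset of Lemma~\ref{lem:exponents}. For a real
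parameter $H$, and for $e\in\mathcal E$ and $\tau\in\{-1,1\}$, put
\begin{equation}\label{eq:v}
g_k=Hf^{(k)}+1,\qquad
v_{e,\tau}=(Hq+\tau)\prod_{k=1}^ng_k^{2e_k},\qquad
\chi_{e,\tau}(t)=\prod_{i=1}^n\bigl(t-v_{e,\tau}(\alpha_i)\bigr).
\end{equation}
The degree of $v_{e,\tau}$ is at most $d+2Mn^2$. By Lemma~\ref{lem:symmetric},
the coefficients of $\chi_{e,\tau}$ are integer polynomials in $H$ and the input,
with constant-depth circuits of polynomial size. Apply
Proposition~\ref{prop:phase} to every $\chi_{e,\tau}$, average the outputs, and
round to a nearest integer. This defines a function $\Psi(f,q,H)$ with a
constant-depth sign representation of polynomial size.

Fix $f$ and $q$, and let $H$ be sufficiently large. Then no factor in
$v_{e,\tau}$ vanishes at a root of $f$, so the proposition applies. For a root
$\alpha$, put $u_k=\ph(g_k(\alpha))^2$. Then
\[
\avg_{e,\tau}\ph(v_{e,\tau}(\alpha))
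=\Bigl(\avg_\tau\ph(Hq(\alpha)+\tau)\Bigr)\Bigl(\avg_eu^e\Bigr).
\]
If $\alpha$ is real, the second factor is $1$. The first is $\sgn q(\alpha)$,
including when $q(\alpha)=0$. If $\alpha$ is not real, take $j$ from
Lemma~\ref{lem:angle}. As $H$ grows, $u_j$ tends to $\ph(f^{(j)}(\alpha))^2$, so
\eqref{eq:far} gives $|u_j-1|\ge1/(5n)$. The product then has modulus at most
$1/(10n)$.

Summing over the roots, we see that the number being rounded is within
$1/10+1/20$ of $\TaQ^*(f,q)$. Thus $\Psi(f,q,H)=\TaQ^*(f,q)$ for large $H$, and
Lemma~\ref{lem:limit} removes $H$.

To discard multiplicities, put $S_k=\sum_{j=0}^k(f^{(j)})^2$. At a real root,
$S_k$ is positive if the multiplicity is at most $k$, and zero otherwise. Hence
\begin{equation}\label{eq:distinct}
\TaQ(f,q)=\sum_{k=1}^n\frac{\TaQ^*(f,qS_k)-\TaQ^*(f,qS_{k-1})}{k},
\end{equation}
where each summand is an integer of absolute value at most $n$.
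\end{proof}

\begin{remark}[Sign gates do not help with the remainder sequence]
Ferman's lower bound holds for sign circuits over $\R$. His proof uses the
branching gates only when it removes them on a Zariski-open set
\cite[Lemma~2.4]{Fer}. To remove sign gates instead, process them in topological
order. The argument of each is either identically zero or has constant nonzero
sign on a smaller open ball, and open balls are Zariski dense. So in one and the
same model the remainder sequence of a general pair is hard, while the Tarski
query is easy.
\end{remark}

\section{From root counting to quantifier elimination}

\subsection{Listing sign vectors}

We use the following hash function twice. Let $U_0,\ldots,U_{R-1}$ be nonzero
real numbers. Put $b_r=1$ if $U_r<0$, and $b_r=0$ otherwise. Let $K$ be a finite
field of characteristic two, with trace $\tr\colon K\to\{0,1\}$. For $a,c\in K$,
put
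\[
h_a(b)=\sum_rb_ra^r,\qquad G_{a,c}=\prod_{r:\ \tr(ca^r)=1}U_r.
\]
Then
\begin{equation}\label{eq:hash}
\sgn G_{a,c}=(-1)^{\tr(c\,h_a(b))}.
\end{equation}
Two distinct vectors have the same hash for fewer than $R$ values of $a$. So if
$|K|>RA^2$, then on any set of at most $A$ vectors some $h_a$ is injective.

\begin{proposition}\label{prop:signs}
There is a constant-depth sign representation of size $(s+n)^{O(1)}$ that takes
$T_1,\ldots,T_s\in\R[x]$, of degree at most $n$, and lists exactly the vectors
$(\sgn T_i(x))_{i\le s}$ with $x\in\R$. The list may contain repetitions and
blank entries.
\end{proposition}

\begin{proof}
We first list the sign vectors at the real roots of a given monic $f$ of degree
at most $2n$. Let $U_0,\ldots,U_{R-1}$ be the $R=2s$ polynomials $HT_i\pm1$. For
large $H$ they are nonzero at each real root $\alpha$, and their sign pattern
$b(\alpha)$ determines every $\sgn T_i(\alpha)$. Choose $K$ with
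$4n^2R<|K|\le8n^2R$. By \eqref{eq:hash} and orthogonality of characters,
\[
\frac1{|K|}\sum_{c\in K}(-1)^{\tr(cz)}\TaQ(f,VG_{a,c})
=\sum_{\alpha:\ h_a(b(\alpha))=z}\sgn V(\alpha).
\]
Compute this for all $a,z\in K$ and all $V\in\{1,U_0,\ldots,U_{R-1}\}$. The roots
with hash $z$ exist and share one pattern exactly when the value for $V=1$ is
positive and all the other values have that same absolute value. In that case
output the corresponding sign vector, and otherwise output a blank. Every output
is correct. Every sign vector at a root is output, because some $h_a$ is
injective on the patterns. Remove $H$ by Lemma~\ref{lem:limit}.

By Rolle's theorem, each sign vector on $\R$ occurs near $\pm\infty$ or at a real
root of a nonconstant polynomial $g$ among the $T_i$ and $(T_iT_j)'$. The vectors
near $\pm\infty$ are read from the signs of the coefficients. For each
$g=\sum g_ix^i$ and each $1\le k\le2n$, apply the first part to
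\[
f=x^k+\sum_{i<k}g_ig_k^{k-1-i}x^i
\qquad\text{and}\qquad
g_k^{2n}T_j(x/g_k)\quad(1\le j\le s).
\]
Their coefficients are polynomials in the input. If $\deg g=k$, then the roots of
$f$ are $g_k$ times those of $g$, and we obtain the sign vectors at the roots of
$g$. If $\deg g\ne k$, which the signs of the $g_i$ reveal, we output blanks.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qe}]
Suppose a predicate $\Phi(y,x)$, with $x$ a single variable, has a constant-depth
sign representation. Extract the coefficients of its test polynomials with
respect to $x$ and apply Proposition~\ref{prop:signs}. Run a copy of the
threshold circuit on each listed vector, and take the disjunction or conjunction
of the results. This represents $\exists x\,\Phi$ or $\forall x\,\Phi$ in
constant depth and polynomially larger size. Start from the quantifier-free part
and repeat $\ell$ times.
\end{proof}

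\subsection{Many variables at once}

\begin{proof}[Proof of Theorem~\ref{thm:exists}]
Introduce variables $z_1,\ldots,z_s$ and put
\[
P=\sum_{\sigma_i=0}P_i^2+\sum_{\sigma_i\ne0}(\sigma_iz_i^2P_i-1)^2.
\]
The system is solvable exactly when the nonnegative polynomial $P$ has a real
zero. Rename its $m=\ell+s$ variables $x_1,\ldots,x_m$. With $D=2d+5$ and
positive parameters $\Omega,\lambda,H$, define
\begin{equation}\label{eq:critical}
F=(D+1)\lambda P+\sum_{i=1}^mx_i^{D+1}-\Omega,\qquad
w=H^mF+\sum_{i=1}^mH^{i-1}x_i.
\end{equation}
The complex critical points $\xi$ of $F$ are the solutions of
$x_i^D+\lambda\,\partial P/\partial x_i=0$. Lemma~\ref{lem:symmetric} applies to
this system. It computes the real monic polynomial
\[
\chi(t)=\prod_\xi(t-w(\xi)),
\]
of degree $D^m$, in size $D^{O(m^2)}$ and absolutely bounded depth.

Take $\Omega$ large, then $\lambda$ large in terms of $\Omega$, and then $H$
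large in terms of both. We claim that $P$ has a real zero if and only if $\chi$
has a negative real root.

At a nonreal critical point, $\im w(\xi)$ is a nonzero polynomial in $H$, so
$w(\xi)$ is not real. At a real critical point with $F(\xi)\ne0$, the signs of
$w(\xi)$ and $F(\xi)$ agree.

If $P$ has a real zero, then $F$ is negative there. Since $D+1$ is even, $F$
tends to $+\infty$ at infinity. It therefore attains a negative minimum at a real
critical point, which gives a negative root of $\chi$. If $P$ has no real zero,
then it has a positive minimum on the compact set $\sum x_i^{D+1}\le\Omega$. For
large $\lambda$, $F$ is then positive on all of $\R^m$, and $\chi$ has no negative
root. This proves the claim.

The number of negative roots is $(\TaQ(\chi,t^2)-\TaQ(\chi,t))/2$. Apply the
representation from Theorem~\ref{thm:main}, and use Lemma~\ref{lem:limit} to
remove $H$, $\lambda$ and $\Omega$, in that order.
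\end{proof}

\section{Complexity-theoretic implications}

We now apply the construction at exponential scale. In this section $\nu$ is the
size parameter, and \emph{exponential} means at most $2^{\poly(\nu)}$.

\subsection{Explicit polynomials}

The counting hierarchy is
$\CH=\mathsf{PP}\cup\mathsf{PP}^{\mathsf{PP}}\cup\cdots$. Consider integer
polynomials $T_{\nu,j}$ in $\poly(\nu)$ variables, indexed by strings $j$ of
length $\poly(\nu)$, with exponential degree and exponential coefficient length.
Call the family \emph{explicit} if the sign and any given bit of any given
coefficient can be computed in $\CH/\poly$. Here $\nu$ is given in unary, and
exponents and bit positions are given in binary. We use two known facts.

\begin{description}
\item[Closure.] Explicit families are closed under sums and products of
exponentially many members, coefficient extraction, and exact division by
explicit integers. For integers, this is the uniform $\mathsf{TC}^0$ arithmetic
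of \cite{HAB} at exponential scale; see \cite{Bur,KP11}. The polynomial case
follows by Kronecker substitution at a large power of two.

\item[Collapse.] Suppose the permanent has constant-free circuits of polynomial
size. Then $\CH\subseteq\mathsf P/\poly$ \cite{Bur}. Moreover, if a multilinear
family has a $\{0,1\}$-valued coefficient function in $\mathsf P/\poly$, then
each member, multiplied by a suitable power of two, has a constant-free circuit
of polynomial size. This is Valiant's criterion together with the constant-free
completeness theorem for the permanent \cite{Koi,Bur}.
\end{description}

The following consequence is standard; compare \cite{Bur,KP11}.

\begin{lemma}\label{lem:evaluate}
Suppose the permanent has constant-free circuits of polynomial size. For an
explicit family, a constant-free circuit of size $\poly(\nu)$ computes a positive
multiple of $T_{\nu,j}(y)$ from $y$ and the bits of $j$.
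\end{lemma}

\begin{proof}
Treat positive and negative coefficients separately. Each part has the form
$\sum_{a,i}b(j,a,i)2^iy^a$, where the Boolean function $b$ lies in
$\CH/\poly=\mathsf P/\poly$. Form the multilinear polynomial with coefficient
$b(j,a,i)$ on the monomial whose exponents are the bits of $j$, of the complement
of $j$, of $a$, and of $i$. A power of two times this polynomial has a small
circuit. Substitute the given index bits, their complements, the powers
$y_t^{2^k}$, and the integers $2^{2^k}$ for the four groups of variables. The
last two groups are computed by repeated squaring. Finally, equalize the powers
of two in the two parts and subtract.
\end{proof}

\begin{lemma}[The construction is explicit]\label{lem:explicit}
Consider a family of systems $\sgn P_i(y,x)=\sigma_i$, with $\poly(\nu)$
conditions on explicit polynomials, where $\sigma$ is part of the index. There is
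an explicit family $(T_j(y))$ such that solvability in $x$ is decided by a
$\CH/\poly$ computation with oracle access to $j\mapsto\sgn T_j(y)$. In
particular, if there are no variables $y$, then solvability is in $\CH/\poly$.
\end{lemma}

\begin{proof}
Follow the proof of Theorem~\ref{thm:exists}, using the second multiset of
Lemma~\ref{lem:exponents}. Here $m=\poly(\nu)$, while $D$ and $n=D^m$ are
exponential. So the exponent vectors have indices of length $\poly(\nu)$, and
their entries are computable in polynomial time.

The test polynomials come from the $P_i$ through \eqref{eq:critical},
\eqref{eq:v}, \eqref{eq:distinct}, \eqref{eq:corner} and \eqref{eq:quantize},
together with \eqref{eq:trace}, \eqref{eq:newton} and Lemma~\ref{lem:limit}.
These formulas use a bounded number of nested sums, products and coefficient
extractions, all over exponential ranges. Derivatives are Taylor coefficients
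multiplied by factorials. The denominators in \eqref{eq:newton} are cleared by
multiplying by $(\Delta!)^{\Delta+1}$, which is divided out at the end. By
closure, the test polynomials are explicit.

The Boolean part finds highest nonzero coefficients, finds consecutive corners,
and counts, adds and rounds. This is a bounded nesting of quantifiers and counts
over exponential ranges, with polynomial-time arithmetic on indices and counts.
It therefore lies in $\CH$ relative to the signs. If there are no variables $y$,
the test polynomials are explicit integers, and their signs are in $\CH/\poly$.
\end{proof}

\subsection{Proof of the transfer theorem}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Deciding whether a real polynomial of degree at most four in $\nu$ variables has
a real zero is $\mathsf{NP}_\R$-complete \cite{BSS}. Let $y\in\R^k$, with
$k=O(\nu^4)$, be its coefficient vector. By Lemma~\ref{lem:explicit}, the answer
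is computed in $\CH/\poly$ from the signs of an explicit family $(T_j(y))$. There
are exponentially many such signs, so we compress them.

\emph{Compressing the signs.}
Let $U_0,\ldots,U_{R-1}$ be the polynomials $HT_j(y)\pm1$. By Warren's theorem
\cite{War}, they take at most $A=2^{\poly(\nu)}$ zero-free sign patterns on
$\R^{k+1}$. Choose a field $K$ of size $2^\kappa>RA^2$, with $\kappa=\poly(\nu)$,
and choose $a\in K$ such that $h_a$ is injective on these patterns. The
description of $K$ and the element $a$ form an advice string. Let
$G_1,\ldots,G_\kappa$ be the products $G_{a,c}$ as $c$ runs through a basis of
$K$. They are explicit. By \eqref{eq:hash}, their signs determine the hash, and
hence the pattern.

Fix the input $y$. Each $U_r(y,H)$ is a nonzero polynomial in $H$, so it has an
eventual nonzero sign. These eventual signs determine all the $\sgn T_j(y)$. Let
$\gamma_t$ be the eventual sign of $G_t(y,H)$. By injectivity, the eventual sign
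of $U_r$ is negative exactly when the system
\[
\sgn G_t(y',H')=\gamma_t\quad(1\le t\le\kappa),\qquad
\prod_iU_i(y',H')^2>0,\qquad U_r(y',H')<0
\]
has a real solution $(y',H')$. This system has polynomially many conditions and
no free real parameters. By Lemma~\ref{lem:explicit}, its solvability is a
$\CH/\poly$ function of $\gamma$ and $r$. Consequently the answer for $y$ is a
$\CH/\poly$ function of the $\kappa$ signs $\gamma_t$. Under our hypothesis, this
function has a Boolean circuit of polynomial size.

\emph{Finding the compressed signs.}
The polynomials
\[
C_{t,i}(y)=[H^i]G_t(y,H),\qquad
Z_{t,i}(y)=\sum_{i'\ge i}C_{t,i'}(y)^2
\]
are explicit, and $Z_{t,i}(y)>0$ exactly when $i\le\deg_HG_t(y,H)$. By
Lemma~\ref{lem:evaluate}, binary search finds this degree $i$ with polynomially
many operations and sign tests. Then $\gamma_t=\sgn C_{t,i}(y)$.

We have obtained constant-free circuits with sign gates, of polynomial size, for
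an $\mathsf{NP}_\R$-complete problem. Write their descriptions, in order of
$\nu$, as the base-four digits of one real number, using only the digits $1$ and
$2$. A Blum--Shub--Smale machine with this constant extracts the $\nu$th circuit
in polynomial time and evaluates it. Hence $\mathsf P_\R=\mathsf{NP}_\R$. The last
assertion of the theorem follows because the permanent lies in $\mathsf{VNP}^0$.
\end{proof}

\section{Conclusion}

Sturm's algorithm behaves like Euclid's: its sequence of remainders has no
polynomial-size constant-depth circuits, but the invariant it was designed to
compute does. Over the reals this invariant is enough for quantifier elimination.
Its constant-depth circuits, taken at exponential scale, show that separating
$\mathsf P_\R$ from $\mathsf{NP}_\R$ would prove a lower bound for the permanent.

Two limitations remain. The polynomial-size exponent set of
Lemma~\ref{lem:exponents} is chosen probabilistically, and the explicit set given
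there has size $n^{O(\log n)}$. An explicit set of polynomial size would make the
circuits of Theorem~\ref{thm:main} uniform. Also,
Theorem~\ref{thm:transfer} assumes constant-free circuits for the permanent, and
we have not proved it for circuits with arbitrary real constants.

\end{document}
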